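# Zero-freeness and approximate counting up to the spectral threshold: Ising models and permanents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the zero-field Ising partition function is nonzero for every complex symmetric interaction matrix of operator norm at most 1/2. The same holds for all O(N) models. We also prove that per(I+A) ≠ 0 for every complex matrix A of operator norm at most 1/3. Both constants are optimal.

This gives a deterministic quasi-polynomial approximation algorithm for zero-field Ising models throughout the regime λ_max − λ_min < 1, that is, up to the known NP-hardness threshold. It also gives a polynomial-time randomized algorithm for complex inputs. Finally, we show that condition number 2 is the exact threshold for approximating permanents of positive definite matrices.

## 1. Introduction

Throughout, $\|\cdot\|$ is the operator norm of a matrix. Fix an integer $N\ge1$. Let $\sigma_1,\dots,\sigma_n$ be independent and uniform on the sphere of radius $\sqrt N$ in $\mathbb R^N$. For a complex symmetric $n\times n$ matrix $J$, put
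$$Z_N(J)=\mathbb E\exp\Big(\tfrac12\sum_{i,j}J_{ij}\langle\sigma_i,\sigma_j\rangle\Big).$$
This is the partition function of the zero-field $O(N)$ model. The case $N=1$ is the Ising model.

### 1.1 The problems and the best previous results

**Ising models.** For real $J$, the *spectral condition* is $\lambda_{\max}(J)-\lambda_{\min}(J)<1$. Under it, Bauerschmidt and Bodineau [7] proved a log-Sobolev inequality. Eldan, Koehler and Zeitouni [13] and Anari et al. [2] proved rapid mixing of Glauber dynamics, and Chen, Chen, Yin and Zhang [10] reached the critical value 1. These results give randomized approximation schemes. Beyond 1, approximation is NP-hard, even at zero field [14, 15].

This leaves open the following question.

> Does the spectral condition imply that the partition function has no complex zeros, and can the partition function then be approximated deterministically?

To my knowledge, neither was known even with 1 replaced by an arbitrarily small constant. The existing zero-free regions and deterministic relative approximations need hypotheses of other kinds:

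- bounded row sums $\sum_j|J_{ij}|$ (Barvinok and Barvinok [6]);
- bounded degree and tree uniqueness (Liu, Sinclair and Srivastava [16]);
- entries of size $O(1/n)$ and $\lambda_{\max}$ bounded below 1 (Yi [24], in polynomial time);
- a random instance, such as the Sherrington–Kirkpatrick model or a random regular graph [8, 11];
- ferromagnetic couplings, as in the Lee–Yang theorem.

None of these covers, for example, $J=cH/\sqrt n$ with $H$ a symmetric Hadamard matrix. Montanari and Ren [19] study the limiting free energy under a spectral condition.

**Permanents.** Brenner [9] proved that $\operatorname{per}(I+A)\ne0$ if every row of $A$ has $\ell^1$ norm below 1, and Barvinok [4] derived a quasi-polynomial algorithm. In terms of $\|A\|$, this gives only the radius $n^{-1/2}$.

For positive definite matrices with eigenvalues in $[1,2]$, Barvinok [5] gave a randomized approximation scheme. For general positive semidefinite matrices, approximation is NP-hard [18, 12]; see [1] for the optimal exponential ratio. I know of no earlier deterministic relative approximation in Barvinok's range, and of no result showing that 2 is the threshold.

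### 1.2 New results

**Theorem 1 (zeros).**

(a) If $J$ is complex symmetric and $\|J\|\le1/2$, then $Z_N(J)\neq0$.

(b) If $A$ is a complex matrix and $\|A\|\le1/3$, then $\operatorname{per}(I+A)\ne0$.

(c) Neither constant can be increased, even for complex multiples of real symmetric matrices. In (a) this holds for each $N$.

We have $Z_N(J+cI)=e^{cNn/2}Z_N(J)$. So for real $J$, part (a) gives
$$Z_N(\beta J)\ne0\quad\text{for all }\beta\in\mathbb C\text{ with }|\beta|\,\big(\lambda_{\max}(J)-\lambda_{\min}(J)\big)\le1 .$$
Parts (b) and (c) say that every root of $\operatorname{per}(zI-A)$ satisfies $|z|\le3\|A\|$, and that 3 is optimal.

We treat the two problems together, with this notation.

| Case | $M$ | $Z(M)$ | $q_0$ |
|---|---|---|---|
| spin | $2J$ | $Z_N(J)$ | $N/4$ |
| permanent | $3A$ | $\operatorname{per}(I+A)$ | $1/2$ |

For $\|M\|\le 1$, we define $\log Z(M)$ by continuation along $z\mapsto Z(zM)$ from $Z(0)=1$.

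**Theorem 2 (algorithms).** Let $n\ge2$, let $M$ have entries in $\mathbb Q(\sqrt{-1})$, and let $0<\varepsilon,\delta<1$. One can compute $\log Z(M)$ within additive error $\varepsilon$:

(a) deterministically in time $n^{O(\delta^{-1}\log(n/\delta\varepsilon))}$, if $\|M\|\le1-\delta$;

(b) deterministically in time $(n/\delta\varepsilon)^{O(\delta^{-1}\log\Delta)}$, if in addition every row and column has at most $\Delta$ nonzero entries, where $\Delta\ge2$;

(c) with probability at least $3/4$ in time polynomial in $n$ and $1/\varepsilon$, if $\|M\|\le1$.

These bounds omit a factor polynomial in the input length. Implied constants may depend on $N$.

After a diagonal shift, part (a) covers every real $J$ with $\lambda_{\max}-\lambda_{\min}$ bounded below 1. After scaling, it covers every positive definite matrix with condition number $\kappa$ bounded below 2, because then $(\kappa-1)/(\kappa+1)<1/3$. The second range is also optimal.

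**Theorem 3 (hardness).** Fix rationals $0<c<1/2$ and $0<c'<1-2c$. It is NP-hard to approximate $\operatorname{per}B$ within a factor $\exp(n^{c'})$ for rational symmetric $n\times n$ matrices with $I\preceq B\preceq(2+n^{-c})I$.

### 1.3 Method and credit

We start from an idea in Barvinok's paper on systems of quadratic equations [3]. He writes the Gaussian integral of a product of functions of quadratic forms as an average of $\det^{-1/2}(I-\sum t_iQ_i)$ over a product measure in $t$. He shows that this average is nonzero by conditioning on coordinates, and then applies Taylor interpolation.

We put both of our problems in that form. Barvinok controls the average through the absolute values of the Taylor coefficients of $\log\det$, which requires sparsity. We show instead that each one-coordinate conditional average, although complex, acts on holomorphic functions as a *probability measure*. This produces a genuine Markov chain, and the Schwarz lemma shows that it contracts.

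Positive representations of complex weights go back to the complex Langevin method of Parisi [20] and Klauder. Sjöstrand and Wang [23] used such representations rigorously, and Salcedo [22] proposed a heat-bath version as a numerical method. Liu, Wang, Yin and Yu [17] derived zero-freeness from the convergence of Glauber dynamics with complex transition weights.

## 2. A determinant representation

Let $\overline{\mathbb D}$ be the closed unit disc. Let $\mathcal A_n$ be the Banach algebra of continuous functions on $\overline{\mathbb D}^n$ that are holomorphic in the interior, with the supremum norm. Polynomials are dense in $\mathcal A_n$, and an element with no zeros on $\overline{\mathbb D}^n$ is invertible.

Write $(\alpha)_k=\alpha(\alpha+1)\cdots(\alpha+k-1)$. We choose parameters as follows.

- **Spin case:** $\alpha=N/2$ and $c_k=(\alpha/2)^k/(\alpha)_k$ for $k\ge0$.
- **Permanent case:** $\alpha=1$, $c_0=1$, $c_1=1/3$, and $c_k=0$ for $k\ge2$.

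Define a bounded functional on $\mathcal A_1$ by
$$\ell(f)=\int_0^{2\pi}f(e^{\mathrm i\theta})\sum_{k\ge0}c_ke^{-\mathrm ik\theta}\,\frac{d\theta}{2\pi},\qquad\text{so that }\ell(t^k)=c_k .$$
Let $\ell_i:\mathcal A_n\to\mathcal A_n$ apply $\ell$ in the variable $t_i$. The function $\ell_if$ does not depend on $t_i$. Put $\Lambda=\ell_1\cdots\ell_n$, which is scalar-valued. Since $c_0=1$, we have $\Lambda\ell_i=\Lambda$.

For $\|M\|<1$ and $T=\operatorname{diag}(t_1,\dots,t_n)$, put
$$w_M(t)=\det(I-TM)^{-\alpha}:=\exp\Big(\alpha\sum_{k\ge1}\frac{\operatorname{tr}(TM)^k}{k}\Big).$$
This function is holomorphic and nonzero on a neighbourhood of $\overline{\mathbb D}^n$.

**Lemma 4.** If $\|M\|<1$, then $Z(M)=\Lambda(w_M)$.

*Proof.* In the permanent case, let $M_S$ denote the principal submatrix on $S$. By MacMahon's master theorem, the coefficient of $\prod_{i\in S}t_i$ in $\det(I-TM)^{-1}$ is $\operatorname{per}M_S$. Hence
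$$\Lambda(w_M)=\sum_S3^{-|S|}\operatorname{per}M_S=\sum_S\operatorname{per}A_S=\operatorname{per}(I+A).$$

In the spin case, $\mathbb E\langle x,\sigma_1\rangle^{2k}=|x|^{2k}N^k(1/2)_k/(\alpha)_k$ for $x\in\mathbb R^N$. Also $(2k)!=4^kk!\,(1/2)_k$. Therefore
$$\mathbb E\,e^{\langle x,\sigma_1\rangle}=\sum_{k\ge0}\frac{c_k|x|^{2k}}{k!}=\ell\big(e^{t|x|^2}\big).\tag{1}$$

First let $J$ be real positive definite with $\|J\|<1/2$. Let $\varphi_1,\dots,\varphi_n\in\mathbb R^N$ be the rows of a matrix whose columns are independent centred Gaussian vectors with covariance $J$. Then
$$Z_N(J)=\mathbb E_\varphi\prod_i\mathbb E_{\sigma_i}e^{\langle\varphi_i,\sigma_i\rangle}
=\Lambda\Big(\mathbb E_\varphi e^{\sum_it_i|\varphi_i|^2}\Big)=\Lambda\big(\det(I-2TJ)^{-N/2}\big).$$
Fubini's theorem applies because $\mathbb E\exp\sum_i|\varphi_i|^2<\infty$.

Both ends of this identity are holomorphic on the ball of complex symmetric $J$ with $\|J\|<1/2$. They agree on a nonempty open set of real symmetric matrices, so they agree on the ball. ∎

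## 3. One-coordinate averages are positive

For $|a|<1$, put $\lambda(a)=\ell\big((1-at)^{-\alpha}\big)$.

**Lemma 5.** We have $\lambda(a)=e^{\alpha a/2}$ in the spin case and $\lambda(a)=1+a/3$ in the permanent case. For each $|a|<1$ there is a probability density $p_a$ with respect to $d\theta/2\pi$ such that
$$\frac{\ell\big(f(t)(1-at)^{-\alpha}\big)}{\lambda(a)}=\int_0^{2\pi}f(e^{\mathrm i\theta})\,p_a(\theta)\,\frac{d\theta}{2\pi}\qquad\text{for all }f\in\mathcal A_1.\tag{2}$$

*Proof.* The formula for $\lambda$ in the permanent case is immediate. In the spin case, $c_{j+m}(\alpha+j)_m=c_j(\alpha/2)^m$. So the binomial series gives
$$\ell\big(t^j(1-at)^{-\alpha-j}\big)=c_j\,e^{\alpha a/2}\qquad(j\ge0).\tag{3}$$
Taking $j=0$ gives the formula for $\lambda$.

Let $m_k$ be the left side of (2) for $f=t^k$. For $|u|<1$ define
$$G(u,a)=\sum_{k\ge1}m_ku^k=\frac{u}{\lambda(a)}\,\ell\Big(\frac{t}{1-ut}\,(1-at)^{-\alpha}\Big).$$
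We will show that $G$ extends to an entire function of $u$, and that
$$\operatorname{Re}G(u,a)>-\tfrac12\qquad(|u|<1,\ |a|<1).\tag{4}$$
Given these two facts, set
$$p_a(\theta)=1+2\operatorname{Re}G(e^{-\mathrm i\theta},a).\tag{5}$$
This function is nonnegative, and $\int e^{\mathrm ik\theta}p_a\,d\theta/2\pi=m_k$ for every $k\ge0$. So (2) holds for polynomials, and by density on all of $\mathcal A_1$.

*Permanent case.* Here $G(u,a)=u/(3+a)$, which has modulus less than $1/2$.

*Spin case.* For small $u$ and $a$, we have, uniformly for $t\in\overline{\mathbb D}$,
$$\frac t{1-ut}=\sum_{k\ge0}(u-a)^k\Big(\frac t{1-at}\Big)^{k+1}.$$
By (3) and analytic continuation,
$$G(u,a)=u\,Y(u-a),\qquad\text{where }Y(y)=\sum_{k\ge0}c_{k+1}y^k .$$
The function $Y$ is entire. The recurrence $(\alpha+k)c_{k+1}=(\alpha/2)c_k$ gives
$$yY'(y)+\alpha Y(y)=\tfrac\alpha2\big(1+yY(y)\big).\tag{6}$$

Fix $|u|<1$. The harmonic function $a\mapsto\operatorname{Re}\big(uY(u-a)\big)$ attains its minimum over $\overline{\mathbb D}$ at some point $a$ with $|a|=1$. It suffices to prove (4) at this point.

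There the tangential derivative is zero and the outward derivative is nonpositive. So $a\,\partial_aG$ is real and nonpositive. Write $a\,\partial_aG=-\alpha b/2$ with $b\ge0$, which means $uY'(u-a)=\alpha b/(2a)$. Multiplying (6) at $y=u-a$ by $2u/\alpha$ gives
$$b\,(u/a-1)+2G=u+(u-a)G .$$
Since $|u|<1\le|2+a|$, we can solve for $G$:
$$G=\frac{u}{2+a-u}+b\Big(\frac2{1-u/a}+a\Big)^{-1}.$$

Recall that $\operatorname{Re}\frac1{1-v}>\frac12$ whenever $|v|<1$. The first term equals $\frac1{1-v}-1$ with $v=u/(2+a)$, so its real part exceeds $-1/2$. The expression in parentheses has real part greater than $1+\operatorname{Re}a\ge0$, so the second term has nonnegative real part. This proves (4). ∎

## 4. Proof of Theorem 1(a) and (b)

Let $0<r=\|M\|<1$ and $w=w_M$.

### 4.1 The Markov chain

Let $t^{(i)}$ and $T^{(i)}$ be obtained from $t$ and $T$ by setting $t_i=0$. The rank-one determinant formula gives
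$$\det(I-TM)=\det(I-T^{(i)}M)\,\big(1-t_i\,a_i(t)\big),\qquad a_i(t)=\big[M(I-T^{(i)}M)^{-1}\big]_{ii}.$$
The function $a_i\in\mathcal A_n$ does not depend on $t_i$. If $|t_i|<1/r$ and the other coordinates lie in $\overline{\mathbb D}$, then $\|TM\|<1$, so the determinant is nonzero. Consequently
$$|a_i(t)|\le r,\qquad w(t)=w(t^{(i)})\,\big(1-t_ia_i(t)\big)^{-\alpha}\qquad(t\in\overline{\mathbb D}^n).\tag{7}$$

In particular, $\ell_iw=w(t^{(i)})\lambda(a_i)$ has no zeros. So we can define bounded operators on $\mathcal A_n$ by
$$P_if=\frac{\ell_i(wf)}{\ell_i w},\qquad S_M=P_1P_2\cdots P_n .$$
They have two properties.

**Positivity.** By (7) and Lemma 5, $(P_if)(t)$ is the expectation of $f$ after $t_i$ is replaced by a random point of the unit circle with density $p_{a_i(t)}$. So the range of $P_if$ lies in the convex hull of the range of $f$. The same holds for $S_M$, which is one sweep of this Markov chain.

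**Invariance.** Since $P_if$ does not depend on $t_i$, we have $\ell_i(wP_if)=(\ell_iw)P_if=\ell_i(wf)$. Applying $\Lambda$ gives $\Lambda(wP_if)=\Lambda(wf)$, and hence
$$\Lambda(w\,S_Mf)=\Lambda(wf).\tag{8}$$

Let $\operatorname{osc}f$ denote the diameter of $f(\overline{\mathbb D}^n)$.

**Lemma 6.** For every $f\in\mathcal A_n$, we have $\operatorname{osc}(S_Mf)\le r\operatorname{osc}f$.

*Proof.* Fix $t,t'\in\overline{\mathbb D}^n$. For $|\zeta|<1$, let
$$h(\zeta)=(S_{\zeta M/r}f)(t)-(S_{\zeta M/r}f)(t').$$
The map $\zeta\mapsto w_{\zeta M/r}$ is holomorphic with values in $\mathcal A_n$. The function $S_{\zeta M/r}f$ is built from it by products, bounded linear maps, and inversion of invertible elements. So $h$ is holomorphic.

Positivity gives $|h|\le\operatorname{osc}f$. Since $w_0=1$, the function $S_0f=\Lambda f$ is constant, so $h(0)=0$. The Schwarz lemma now gives $|h(r)|\le r\operatorname{osc}f$. ∎

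**Proposition 7.** If $\|M\|=r<1$, then $Z(M)\ne0$. The functional $L_M(f)=\Lambda(w_Mf)/Z(M)$ satisfies, for all $f\in\mathcal A_n$ and $m\ge0$,
$$|L_M(f)|\le\|f\|_\infty,\qquad\|S_M^mf-L_M(f)\|_\infty\le r^m\operatorname{osc}f.\tag{9}$$

*Proof.* The convex hulls of the ranges of $S_M^mf$ are nested compact sets. By Lemma 6, the $m$-th has diameter at most $r^m\operatorname{osc}f$. So their intersection is a single point $L(f)$, and (9) holds with $L$ in place of $L_M$. By (8),
$$\Lambda(wf)=\lim_{m\to\infty}\Lambda(w\,S_M^mf)=L(f)\,\Lambda(w)=L(f)\,Z(M).$$
Take $f=1/w$. Then $1=L(1/w)\,Z(M)$, so $Z(M)\neq0$. It follows that $L=L_M$. ∎

### 4.2 Bounds on the logarithm, and the boundary

Put $q(a)=a\lambda'(a)/\lambda(a)$. This is $Na/4$ in the spin case and $a/(3+a)$ in the permanent case. In both cases $|q(a)|\le q_0|a|$ for $|a|\le1$.

Now let $M\ne0$ have arbitrary norm $r$. By Proposition 7, $F(z)=\log Z(zM)$ is holomorphic for $|z|<1/r$. Let $a_i^{z}$ be the function $a_i$ for the matrix $zM$. Since $w_{zM}(t)$ depends only on $zt$,
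$$z\,\partial_zw_{zM}=\sum_it_i\,\partial_{t_i}w_{zM}.$$
We also have $t\,\partial_t(1-at)^{-\alpha}=a\,\partial_a(1-at)^{-\alpha}$. With (7), this gives
$$\ell_i\big(t_i\,\partial_{t_i}w_{zM}\big)=q(a_i^z)\,\ell_i w_{zM}=\ell_i\big(q(a_i^z)\,w_{zM}\big).$$
Apply $\Lambda$, sum over $i$, and divide by $Z(zM)$:
$$zF'(z)=L_{zM}\Big(\sum_{i=1}^nq(a_i^z)\Big).\tag{10}$$
By (7) and (9),
$$|F'(z)|\le q_0nr\qquad(|z|<1/r).\tag{11}$$

Thus $|F(z)|\le q_0n$, and $|Z(zM)|\ge e^{-q_0n}$, for $|z|<1/r$. The function $Z$ is entire, so this lower bound persists for $|z|=1/r$. This proves Theorem 1(a) and (b). ∎

Write $F(z)=\sum_{k\ge1}b_k(M)z^k$. Cauchy's estimate applied to (11) gives
$$|b_k(M)|\le q_0n\|M\|^k/k.\tag{12}$$
For example, if $\sigma$ is uniform on $\{\pm1\}^n$, then the $k$-th cumulant of $\frac12\sigma^{\mathsf T}J\sigma$ has modulus at most $\frac n4(k-1)!\,(2\|J\|)^k$.

## 5. Proof of Theorem 1(c)

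Let $E_n$ be the $n\times n$ matrix with all entries $1/n$. The matrix $2E_n-I$ is real symmetric of norm 1. Put $\mathcal Z_n(z)=Z\big(z(2E_n-I)\big)$. We show that for every $1<R<3$ and all large $n$, the function $\mathcal Z_n$ has a zero in $|z|<R$.

For real $0<z<3$, we can write
$$\mathcal Z_n(z)=e^{nh(z)}\,V_n(\gamma(z)),\qquad V_n(\gamma)=\mathbb E\,\psi\big(\sqrt{\gamma/n}\;g\big)^n,$$
where $g$ is a standard Gaussian vector in $\mathbb R^d$.

- In the spin case, take $d=N$, $h=-Nz/4$, $\gamma=z$, and let $\psi$ be the function in (1).
- In the permanent case, take $d=2$, $h=\log(1-z/3)$, $\gamma=2z/(3-z)$, and $\psi(x)=1+|x|^2/2$.

The permanent case uses the identity
$$\operatorname{per}(I+\gamma E_n)=\sum_k\binom nk k!\,(\gamma/n)^k=\mathbb E(1+\gamma X/n)^n,\tag{13}$$
where $X=|g|^2/2$ is exponential with mean 1.

In both cases $1+|x|^2/2\le\psi(x)\le e^{|x|^2/2}$. If $0<z<1$, then $\gamma<1$ and $1\le V_n\le(1-\gamma)^{-d/2}$. If $z>1$, then $\gamma>1$, and for each fixed $s>0$,
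$$V_n\ge(1+\gamma s)^n\,\mathbb P\big(|g|^2\ge2sn\big)=\exp\big(n[\log(1+\gamma s)-s]-o(n)\big).$$
For small $s$, this grows exponentially in $n$.

Suppose infinitely many $\mathcal Z_n$ have no zero in $|z|<R$. The corresponding functions $n^{-1}\log\mathcal Z_n-h$ are holomorphic there and vanish at 0. Their real parts are uniformly bounded above, because $|Z_N(J)|\le e^{Nn\|J\|/2}$ and a permanent is bounded by the product of the $\ell^1$ norms of its rows.

By the Borel–Carathéodory and Montel theorems, a subsequence converges to a holomorphic function. This limit vanishes on $(0,1)$ and has positive real part on $(1,R)$, contradicting the identity theorem. ∎

## 6. Proof of Theorem 2

**(a)** We use Barvinok's Taylor interpolation. By (12),
$$\Big|\log Z(M)-\sum_{k\le m}b_k(M)\Big|\le q_0n(1-\delta)^{m+1}/\delta .$$
So it suffices to compute $b_1,\dots,b_m$ for some $m=O(\delta^{-1}\log(n/\delta\varepsilon))$.

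Write $Z(zM)=\sum_k e_kz^k$. In the permanent case, $e_k=\sum_{|S|=k}\operatorname{per}A_S$. In the spin case,
$$e_k=\frac1{k!}\,\mathbb E\Big(\tfrac12\sum_{i,j}J_{ij}\langle\sigma_i,\sigma_j\rangle\Big)^k .$$
We evaluate this by expanding into monomials, whose averages over spheres are explicit rational numbers. In both cases the cost is $n^{O(k)}$. The $b_k$ then follow from $ke_k=\sum_{j=1}^kjb_je_{k-j}$.

**(b)** We use the connected-set method of Patel and Regts [21]. For $S\subseteq[n]$, put
$$\beta_k(S)=\sum_{U\subseteq S}(-1)^{|S\setminus U|}b_k(M_U),\qquad\text{so that }b_k(M)=\sum_S\beta_k(S).$$
The coefficient $b_k$ is a homogeneous polynomial of degree $k$ in the entries of $M$. The number $\beta_k(S)$ is the sum of its monomials whose indices form exactly the set $S$. So $\beta_k(S)=0$ if $|S|>2k$.

Join $i$ and $j$ when $M_{ij}\ne0$ or $M_{ji}\ne0$. This graph has maximum degree at most $2\Delta$. Since $b_k$ is additive over diagonal blocks, $\beta_k(S)=0$ if $S$ is disconnected.

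A connected set of size at most $2k$ is the vertex set of a walk of length at most $4k$. So there are at most $n\Delta^{O(k)}$ such sets, and we can list them by listing walks.

For $|U|\le2k$, the number $b_k(M_U)$ can be computed with $2^{O(k)}$ operations. In the permanent case, use Ryser's formula. In the spin case, a polynomial of degree at most $2k$ in at most $2Nk$ variables has $2^{O(k)}$ coefficients. The total cost is $\operatorname{poly}(n)\,\Delta^{O(m)}$, as claimed.

**(c)** Put $R=\lceil q_0n\rceil$, and let $\eta$ be a sufficiently small rational constant multiple of $\varepsilon/R$. By (11), $|F'|\le R$ on the open unit disc. Hence $|F''|\le R/\eta$ on $[0,1-\eta]$, and
$$\log Z(M)=\eta^2\sum_{s\in\eta^2\mathbb Z\,\cap\,[\eta,1-\eta]}F'(s)+O(R\eta).$$
So it suffices to estimate each $F'(s)$ in this sum within $O(R\eta)$.

By (10), $F'(s)=L_{sM}(g_s)$, where $g_s=s^{-1}\sum_iq(a_i^s)$ satisfies $\|g_s\|_\infty\le R$. Start the chain for $sM$ at $t=0$, run $m=\lceil\eta^{-1}\log\eta^{-1}\rceil$ sweeps, and output $g_s(t)$. By (9), the bias is at most $2R\eta$.

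Average $O(\eta^{-2}\log\eta^{-1})$ independent runs for each $s$. By Hoeffding's inequality and a union bound, all the estimates have error $O(R\eta)$ with probability at least $3/4$.

It remains to run the chain in finite precision. Divide the circle into $H$ equal arcs. Represent each arc by a point of $\overline{\mathbb D}$ with rational coordinates within distance $O(1/H)$ of it. At each update, choose an arc according to the density (5), and move to its representative. The density is explicit and Lipschitz in $(a,\theta)$, with a constant depending only on $N$. So this step takes polynomial time, with total variation error $O(1/H)$.

For $s\le1-\eta$, the resolvent identity gives
$$|a_i^s(t)-a_i^s(t')|\le\eta^{-2}\max_j|t_j-t'_j|.$$
Couple the exact and discrete chains. As long as they have chosen the same arcs, they choose the same next arc with probability $1-O(\eta^{-2}/H)$. If they agree on all $nm$ updates, their outputs differ by $O(R\eta^{-3}/H)$. So taking $H=\lceil nm\eta^{-4}\rceil$ changes the expected output by $O(R\eta)$. All parameters are polynomial in $n$ and $1/\varepsilon$. ∎

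## 7. Proof of Theorem 3

We reduce from 3-colourability of a connected graph $(V,E)$. As in the Ising reductions [14, 15], we use slightly supercritical mean-field blocks. Put $m=|V|+|E|$ and $\rho=10^{-4}m^{-3}$, and let
$$W=\{y\in\mathbb C^{V\cup E}:\ y_u+y_v+y_e=0\text{ for every edge }e=uv\}.$$

**Lemma 8.** If the graph is 3-colourable, then $W$ contains a vector whose coordinates all have modulus 1. Otherwise, every $y\in W$ satisfies
$$\sum_j|y_j|^4\ge\frac{1+\rho}m\Big(\sum_j|y_j|^2\Big)^2.\tag{14}$$

*Proof.* Given a proper colouring by the cube roots of unity, assign to each edge the root not used by its endpoints. This proves the first claim.

Suppose $y\in W$ violates (14). Scale it so that $\sum|y_j|^2=m$. Then $\sum(|y_j|^2-1)^2<m\rho=\xi^2$, where $\xi=1/(100m)$. So every $|y_j|^2$ is within $\xi$ of 1.

For an edge $e=uv$, let $\theta\in[0,\pi]$ be the angle between $y_u$ and $y_v$. Then
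$$\big|\cos\theta+\tfrac12\big|=\frac{\big||y_e|^2-|y_u|^2-|y_v|^2+|y_u||y_v|\big|}{2|y_u||y_v|}\le\frac{4\xi}{2(1-\xi)}\le3\xi .$$
Hence $|\theta-2\pi/3|\le6\xi$.

Rotate $y$ so that one vertex coordinate is positive. By connectivity, the argument of every $y_v$ is within $6m\xi=0.06$ of a multiple of $2\pi/3$. Colour $v$ by that multiple, modulo $2\pi$. Adjacent vertices of the same colour would have $\theta\le0.12$, which is impossible. So the graph is 3-colourable. ∎

**The construction.** Let $\Pi$ be the orthogonal projection onto $W$. It is a rational symmetric matrix, computable in polynomial time. For a large constant integer $k=k(c,c')$, put
$$n=m^k,\qquad L=n/m,\qquad\eta=\frac1{\lceil2n^c\rceil},\qquad\gamma=\frac1{1-\eta},\qquad B=I_n+\gamma\,\Pi\otimes E_L .$$
Then $n^{-c}/3\le\eta\le n^{-c}/2$, so $I\preceq B\preceq(2+n^{-c})I$. We take $k$ large enough that $\eta\le\rho/(16m)$.

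**Colourable graphs.** Let $y$ be the vector from Lemma 8, so that $\Pi\succeq yy^*/m$. The permanent is monotone on positive semidefinite matrices. Indeed, $\operatorname{per}B=\langle B^{\otimes n}v,v\rangle$, where $v$ is the normalized symmetrization of the tensor product of the standard basis vectors.

The matrix $(yy^*/m)\otimes E_L$ is conjugate to $E_n$ by a diagonal unitary, and such conjugation preserves permanents. So by (13),
$$\operatorname{per}B\ge\mathbb E(1+\gamma X/n)^n\ge(1+\eta)^n\,\mathbb P(X\ge n\eta/\gamma)=(1+\eta)^ne^{-n\eta(1-\eta)}.$$
Since $\log(1+\eta)\ge\eta-\eta^2/2$, we obtain
$$\log\operatorname{per}B\ge n\eta^2/2.\tag{15}$$

**Non-colourable graphs.** By Wick's formula, $\operatorname{per}(I+C)=\mathbb E\prod_i(1+|\zeta_i|^2)$ for a circularly symmetric complex Gaussian vector $\zeta$ with covariance $C$ (see [5]). Let $g$ be a standard complex Gaussian vector in $W$. Put $s_j=\gamma|g_j|^2/L$ and $s=\sum_js_j$. Then
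$$\operatorname{per}B=\mathbb E\exp\Big(L\sum_j\log(1+s_j)\Big).$$

Put $\mu=(1+\rho)/(2m)$ and $\tau=\eta(1+\rho/8)$, so that $\tau<\mu$. For $x\ge0$ we have $\log(1+x)\le x-\frac{x^2}{2(1+x)}$, as one sees by differentiating. With $s_j\le s$ and (14), this gives
$$\sum_j\log(1+s_j)\le s-\frac{\mu s^2}{1+s}=(1-\tau)s+\frac{\tau s-(\mu-\tau)s^2}{1+s}\le(1-\tau)s+\frac{\tau^2}{4(\mu-\tau)}.$$
Since $1-(1-\tau)\gamma=(\tau-\eta)/(1-\eta)\ge\eta\rho/8$, we have
$$\mathbb E\,e^{L(1-\tau)s}=\big(1-(1-\tau)\gamma\big)^{-\dim W}\le\big(8/(\eta\rho)\big)^m .$$
Using $2m\tau\le\rho/4$ and $\tau^2\le\eta^2(1+\rho/3)$, we conclude that
$$\log\operatorname{per}B\le\frac{n\tau^2}{2(1+\rho-2m\tau)}+m\log\frac8{\eta\rho}\le\frac{n\eta^2}2\Big(1-\frac\rho4\Big)+m\log\frac8{\eta\rho}.\tag{16}$$

**The gap.** The bounds (15) and (16) differ by at least
$$\frac{\rho\,n^{1-2c}}{72}-m\log\frac8{\eta\rho}.$$
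Since $m=n^{1/k}$ and $c'<1-2c$, this exceeds $3n^{c'}$ when $k$ is large. An approximation within a factor $\exp(n^{c'})$ therefore decides 3-colourability. ∎

## 8. Limitations

For dense matrices, our deterministic algorithm is quasi-polynomial. We do not obtain deterministic polynomial time in that case.

Our spin results concern zero field, and for zero-freeness some restriction on the field is necessary. Consider an Ising star with $n$ leaves, couplings $z/\sqrt n$, and a fixed field $h>0$ on the leaves. Its interaction matrix has norm $|z|$. Its partition function is proportional to
$$\cosh^n(h+z/\sqrt n)+\cosh^n(h-z/\sqrt n).$$
This vanishes when $\tanh h\,\tanh(z/\sqrt n)=\mathrm i\tan(\pi/2n)$, which has a solution with $|z|=O(n^{-1/2})$. Deterministic approximation with arbitrary fields under the spectral condition is not settled here.
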